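\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{lemA}[theoA]{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\def\E{\mathbb E}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\one{\mathbf 1}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cI{\mathcal I}
\def\cJ{\mathcal J}\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cR{\mathcal R}
\def\cS{\mathcal S}\def\cT{\mathcal T}
\def\HS{\mathrm{HS}}\def\eps{\varepsilon}\def\wh{\widehat}\def\wt{\widetilde}

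\begin{document}
\title[Extended states for the operator of the VRJP]{Absolutely continuous spectrum for the random Schr\"odinger operator of the Vertex Reinforced Jump Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Vertex Reinforced Jump Process with weights $W$ is governed by a random Schr\"odinger operator $H_\beta$, whose unbounded and dependent potential is the inverse of the hitting times of a family of interacting Brownian motions. We prove that on $\Z^d$, $d\ge3$, this operator has extended states. Given a compact interval $I$ of the free band that avoids finitely many energies, the spectrum of $H_\beta/W$ almost surely contains $I$ and is purely absolutely continuous there, as soon as $W$ is large. Since the spectrum is known to be pure point for small $W$, the operator has an Anderson transition.
\end{abstract}
\maketitle

\section{Introduction}
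The time at which a drifted Brownian motion hits $0$ has an inverse Gaussian law. Sabot and Zeng \cite{SZ20} extended this classical fact to Brownian motions with interacting drifts on a network. If $T_x$ are their hitting times, then $\beta_x=1/(2T_x)$ is the random potential of Sabot, Tarr\`es and Zeng \cite{STZ17}. On $\Z^d$, with constant weights $W$ and adjacency operator $P$, it defines the non-negative operator
\[
H_\beta=2\beta-WP .
\]
Its Green function at energy $0$ is the environment of the Vertex Reinforced Jump Process (VRJP), and also the field of the supersymmetric hyperbolic sigma model \cite{ST15,STZ17,SZ19}. At this single energy, exact identities are available, and for $d\ge3$ they give a phase transition \cite{DS10,DSZ10,ST15,Pou}.

Sabot and Zeng \cite{SZ19} asked whether recurrence and transience of the VRJP are reflected by localized and extended states of $H_\beta$. Collevecchio and Zeng \cite{CZ} proved localization for small $W$, and the density of states near $0$ was studied in \cite{DRRZ}. The identities just mentioned fail at positive energies, and to our knowledge it was not known whether $H_\beta$ has any continuous spectrum on $\Z^d$. We prove that for large $W$ almost all of the spectral weight is absolutely continuous. Two parts of the question of \cite{SZ19} remain open: we do not reach the bottom of the spectrum, and we do not show that the spectral transition occurs at the critical point of the VRJP.

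For independent potentials, extended states were obtained on trees by Klein \cite{Klein}. On $\Z^d$, Black, Drogin and Hern\'andez \cite{BDH} proved diffusion up to long finite times. The closest work to ours is the recent preprint of OpenAI \cite{OAI}, which proves purely absolutely continuous spectrum for i.i.d.\ uniform potentials, in a short interval near the edge of the free band. We use no statement from it, but the architecture of our proof is the one found there. The potential is revealed while a self-consistent damping is withdrawn. One propagates bounds on the entrywise square of the resolvent, on its fourth moments and on a Dirichlet form. Atypical regions receive provisional values and are cleared at a later scale. The pseudo-distance and the counting of witnesses used below also appear in \cite{OAI}.

This scheme does not apply directly to $H_\beta$. The covariance of $2\beta/W$ is $W^{-1}(2d-P)+2W^{-2}$, so the potential contains no independent i.i.d.\ component of its own size. Four further ingredients are needed.
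\begin{enumerate}[(1)]
\item Given a spanning tree and a Gaussian field, the potential splits into independent pieces. Each piece has rank $2d+1$ and no sign.
\item The Dirichlet form is therefore replaced by a form on matrix-valued functions. It satisfies a Riccati inequality along a Brownian interpolation.
\item The part of the disorder on which we condition is as strong as the rest. The initial estimate is thus not perturbative, and we derive it from an exact representation of $\beta$ by edge variables.
\item We clear atypical regions by a real algebraic counting argument that works for all energies at once. This gives two-sided bounds on spectral densities and avoids spectral averaging.
\end{enumerate}
Brownian interpolations of resolvents are common in random matrix theory \cite{vSW,YY}. Sabot \cite{Sab26} observed that for Cauchy potentials the squared resolvent obeys a noisy version of the Riccati equation satisfied by the conductances in \cite{SZ20}. The a priori bounds of Section~\ref{sec_init}, which combine matrix concentration and Fourier restriction, follow an idea of \cite{BDH}.

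\section{Statement of the main results}
\subsection{The random potential}
\begin{lemA}[\cite{STZ17,SZ19}]\label{lem_beta}
On a finite connected graph, or on $\Z^d$, there is a random field $\beta$ such that, for finitely supported $t\ge0$,
\begin{equation}\label{laplace}
\E e^{-\langle t,\beta\rangle}=\exp\Big(-W\sum_{\{x,y\}:\,x\sim y}\big(\sqrt{(1+t_x)(1+t_y)}-1\big)\Big)\prod_x(1+t_x)^{-1/2}.
\end{equation}
On a graph with $n$ vertices and a root $o$, one can write $2\beta_x=W\sum_{y\sim x}e^{u_y-u_x}+2\mathsf g\one_{x=o}$. Here $\mathsf g$ is a Gamma$(\frac12)$ variable independent of $u$, $u_o=0$, and $u$ has density
\begin{equation}\label{udensity}
(2\pi)^{-\frac{n-1}2}e^{-\sum_xu_x-\sum_eW_e(\cosh\nabla_eu-1)}\Big(\sum_{\cT}\prod_{\{x,y\}\in\cT}W_{xy}e^{u_x+u_y}\Big)^{1/2},
\end{equation}
with $W_e=W$, the sum being over spanning trees. Formula \eqref{udensity} is a probability density for all positive weights $(W_e)$.
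\end{lemA}

\begin{theoA}[\cite{CZ}]\label{thm_CZ}
For $W$ small enough, $H_\beta$ has almost surely pure point spectrum on $\ell^2(\Z^d)$.
\end{theoA}

\subsection{Extended states: main results}
As $W\to\infty$, the operator $H_\beta/W$ approaches $H_0=2d-P$, whose spectrum is $[0,4d]$. Call a \emph{cluster} of a subset of $\Z^d$ a component for the relation $|x-y|_1\le2$.

\begin{thm}\label{thm_main}
Let $d\ge3$ and let $I\subset(0,4d)\setminus(4\Z\cup\{2d\})$ be a compact interval. There are $W_0,c,C>0$ such that for every $W\ge W_0$, almost surely:
\begin{enumerate}[(i)]
\item the spectrum of $H_\beta/W$ contains $I$ and is purely absolutely continuous in $I$;
\item the spectral measure of $H_\beta/W$ at $\delta_y$ has on $I$ a density with values in $[c,C]$, for every $y$ outside a set all of whose clusters are finite.
\end{enumerate}
\end{thm}

\begin{coro}[Anderson transition]\label{cor_trans}
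Let $d\ge3$. The expected mass of the absolutely continuous part of the spectral measure of $H_\beta$ at $\delta_0$ is $0$ for small $W$, and tends to $1$ as $W\to\infty$.
\end{coro}
\begin{proof}
The first claim is Theorem~\ref{thm_CZ}. The spectral measure of $H_\beta/W$ converges in probability to that of $H_0$, which has no atom. Apply Theorem~\ref{thm_main} to finitely many intervals.
\end{proof}

\subsection{Relation with the Vertex Reinforced Jump Process}
By \cite{SZ19}, the time-changed VRJP started at $0$ is a mixture of Markov processes with rates $\frac12W\psi_y/\psi_x$, where $\psi>0$ solves $H_\beta\psi=0$ outside the origin. Multiplication by $\psi$ turns the generator, on $\ell^2(\psi^2)$, into $-\frac12H_\beta$ plus an operator of rank at most one. Such a perturbation preserves the absolutely continuous spectrum. Hence, for $W\ge W_0$, the generator of the VRJP in its environment has absolutely continuous spectrum on $-\frac W2I$.

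\subsection{Organization of the paper}
Section~\ref{sec_key} gathers deterministic estimates. Section~\ref{sec_states} defines the induction hypothesis and states three propositions, which are proved in Sections~\ref{sec_step}, \ref{sec_clear} and~\ref{sec_init}. Section~\ref{sec_end} deduces Theorem~\ref{thm_main}.

\section{Simple key estimates}\label{sec_key}
\subsection{Notations and quoted tools}
Put $\lambda=W^{-1/2}$ and $s_0=\lambda^2/(2d)$. Throughout, $E\in I$ and $0<s\le s_0$. Constants depend only on $d$ and $I$. Three small constants $c_0,\eps,\kappa_0$ are chosen in this order, and then $W$ is taken large. A quantity is \emph{negligible} if it is $O(s^A)$ for every $A$.

The points of the lattice $\cC=\{x:\sum_jjx_j\equiv0 \bmod 2d+1\}$ are called \emph{centers}. The \emph{star} $S_x$ consists of the center $x$ and its $2d$ neighbours, the \emph{leaves}. The stars partition $\Z^d$, and an edge between two stars joins two leaves. Two centers are adjacent if their stars are, and $|x-y|$ is the resulting graph distance. Until the end of Section~\ref{sec_end} we work on the torus $\Z^d/M\cC$, where $M$ is as large as needed in terms of $s$. Boxes and gradients on $\cC$ refer to a fixed basis of $\cC$.

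For an operator $G$ and centers $x,y$, the block $G_{xy}$ is its restriction to $S_x\times S_y$, and $|G_{xy}|$ is the Hilbert--Schmidt norm of this block. We write $\wh G_{xy}$ for the restriction to leaves. A function on $\cC$ acts as a constant on each star. On a star, set $A^0=\mathrm{diag}(-2d,1,\dots,1)$, the first entry being the center. Let $G^0=(H_0-E-i0)^{-1}$ on $\Z^d$ and $m=G^0_{xx}$.

We use the following known results.
\begin{enumerate}[(T1)]
\item \cite{Tropp,BGM} Let $\int\sum_z\mathsf M_zdB_z$ be an $n\times n$ matrix martingale such that $\int\sum_z(\mathsf M_z\mathsf M_z^*+\mathsf M_z^*\mathsf M_z)dt$ has norm at most $v$. We then say that its \emph{bracket} is at most $v$. Its norm ever exceeds $u$ with probability at most $4ne^{-cu^2/v}$. The same holds for martingales $\sum_jr_j\mathsf M_j$ with $|r_j|\le1$ and deterministic $\mathsf M_j$.
\item \cite{HRS} If $H$ is a Hermitian matrix and $\Phi$ a positivity preserving linear map, then $G^{-1}=H-z-\Phi(G)$ has, for $\im z>0$, a unique solution with $\im G>0$. It is analytic in $z$, and $\|G\|\le1/\im z$.
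\item \cite{Warren} A family of $n$ real polynomials of degree at most $\Delta$ in $p$ variables has at most $(Cn\Delta)^p$ sign patterns.
\item \cite{Green} For a compact hypersurface with at least one non-zero principal curvature at each point, Fourier extension is bounded from $L^2$ to $L^6(\R^d)$, hence to $\ell^6(\Z^d)$.
\item For $d\ge3$, on a box with comparable sides or on the torus, $\|h-\mathrm{mean}(h)\|_6\le C\|\nabla h\|_2$.
\end{enumerate}

Let $\cE(k)=2d-2\sum_j\cos k_j$ be the symbol of $H_0$. The level set $\cF=\{\cE=E\}$ is a smooth analytic hypersurface.

\begin{lem}\label{lem_fermi}
No non-zero linear combination of the functions $e^{\pm ik_j}$ vanishes on a subset of $\cF$ of positive measure. Every point of $\cF$ has a non-zero principal curvature.
\end{lem}
\begin{proof}
Such a combination $\sum_j(\alpha_j\cos k_j+\alpha_j'\sin k_j)$ would vanish on an open piece of $\cF$, where we may assume that no $\sin k_j$ vanishes. There $\alpha_j-\alpha'_j\cot k_j$ does not depend on $j$. Since $d\ge3$, any two coordinates vary independently, so $\alpha_j'=0$ and $\alpha_j=\alpha$. Then $\alpha(2d-E)=0$, so $\alpha=0$.

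The Hessian of $\cE$ is $2\,\mathrm{diag}(\cos k_j)$. If it is non-degenerate, it does not vanish on a hyperplane. If $\cos k_j=0$, the tangent space projects onto the other coordinates. The Hessian then vanishes on it only if all cosines do, that is if $E=2d$.
\end{proof}

The functions $(\cE(\cdot+p)-\cE)/|p|$ lie in a compact set of non-zero combinations. Hence, uniformly in $p\ne0$ and $E$,
\begin{equation}\label{transversal}
\big|\{k\in\cF:\ |\cE(k+p)-E|\le\tau|p|\}\big|\longrightarrow0\qquad(\tau\to0).
\end{equation}

\subsection{Admissible operators}
Let $X\subset\cC$ be a set of \emph{active} centers. Give length $1$ to the edges of $\cC$ with both ends in $X$ and length $0$ to the others, and let $d_X$ be the associated pseudo-distance. We call $X$ \emph{thick} if $d_X(x,y)\ge\frac12|x-y|-s^{-1/10}$ for all $x,y$. A thick set has density at least $\frac13$, as one sees by averaging over the translates of a long geodesic.

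The operator $V-P-E-\Sigma$ is \emph{admissible} if $X$ is thick, $V$ is a real potential with $|V-2d|\le c_0$ on active stars, and $\Sigma=\bigoplus_{x\in X}\Sigma_x$ is complex symmetric, with
\[
\im\Sigma_x\ge0,\qquad|\Sigma_x/s-A^0mA^0|\le c_0 .
\]
Nothing is assumed about $V$ on inactive stars.

Let $J_x$ extend a vector $\psi$ on the leaves by the value $\sum_{y\sim x}\psi_y/(V_x-E)$ at the center. Eliminating the active centers by a Schur complement replaces $\Sigma_x$ by $\wh\Sigma_x=J_x^{\mathsf T}\Sigma_xJ_x+O(s^2)$. If $V_x=2d$, then $\im m=J_x(\im\wh m)J_x^{\mathsf T}$, and $\im\wh m>0$ by Lemma~\ref{lem_fermi}. In that case $J_x^{\mathsf T}A^0J_x$ has eigenvalues $1$ and $1-(2d)^2/(2d-E)^2\ne0$. So, for $c_0$ small,
\begin{equation}\label{coercive}
cs\le\im\wh\Sigma_x\le Cs .
\end{equation}
Unless stated otherwise, resolvents are restricted to active stars. We write $\|G_{x\cdot}\|_p$ for the $\ell^p$ norm of $(|G_{xy}|)_{y\in X}$. On $\ell^2$ families of blocks we define
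\[
\cS(Y)_x=\sum_{y\in X}G_{xy}Y_yG_{yx}.
\]

\begin{lem}\label{lem_basic}
An admissible operator is invertible, and its inverse $G$ has the following properties.
\begin{enumerate}[(i)]
\item $\|G\|\le C/s$, $\|G_{x\cdot}\|_2^2\le C(1+|G_{xx}|)/s$ and $|G_{xy}|\le Cs^{-1}e^{-cs|x-y|}$. The same holds for the Dirichlet restriction of the operator to a union of stars.
\item If two admissible operators, possibly with different active sets, agree within distance $cs^{-2}$ of $x$, then the rows of their inverses at $x$ differ negligibly.
\item Suppose $|G_{xx}|\le C$ on $X$, and let $G'$ be obtained by changing each $\Sigma_x$ by at most $\mu s$, with $\mu$ small. Then $\Delta=G'-G$ satisfies, for every function $h$ on $X$,
\[
|\Delta_{xy}|+s^{1/2}\|\Delta_{x\cdot}\|_2+s^{1/4}\|\Delta_{x\cdot}\|_4+s\|\cS'-\cS\|\le C\mu,\qquad\|[h,\Delta]\|_\HS\le C\mu\|[h,G]\|_\HS .
\]
\end{enumerate}
\end{lem}
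\begin{proof}
By \eqref{coercive} a null vector vanishes on the active stars. The classes of centers at $d_X$-distance zero have bounded diameter. Take a point $y$ of the support with maximal first coordinate in its class. The equation at $y+e_1$ gives a contradiction. (In the Dirichlet case a null vector supported on inactive stars may exist. It does not affect the entries between active stars.)

The first two bounds in (i) follow from \eqref{coercive} and the Ward identity
\begin{equation}\label{ward}
\wh G(\im\wh\Sigma)\wh G^*=\wh G^*(\im\wh\Sigma)\wh G=\im\wh G .
\end{equation}
Conjugating the operator by $\exp(cs\,d_X(x,\cdot))$ changes it only on active leaves, and by at most a small multiple of $s$. This gives the decay. For (ii), use the geometric resolvent identity with the indicator of a $d_X$-ball, whose boundary edges are active.

For (iii), write $\Delta=G\Upsilon G+G\Upsilon G'\Upsilon G$, where $\Upsilon$ is the change of $\Sigma$. Use (i), interpolation, and the identity $[h,G']=(1+G'\Upsilon)[h,G](1+\Upsilon G')$. The bound on $\cS$ comes from the Schur test:
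\begin{equation}\label{schur}
\|\cS'-\cS\|\le Cs^{-1/2}\max_x\|\Delta_{x\cdot}\|_2.\qedhere
\end{equation}
\end{proof}

\subsection{Repairing rare events}
A random set of centers, called \emph{marks}, is \emph{$s$-sparse} if any $n$ centers at mutual distances at least $s^{-5/2}$ are all marked with probability at most $p^n$, where $p$ is negligible. A union of boundedly many sparse sets is sparse. Partition $\cC$ into boxes $\Lambda_0$ with sides between $s^{-2}$ and $2s^{-2}$. Let $\Lambda$ be the union of $\Lambda_0$ and the $3^d-1$ surrounding boxes. The next lemma is a form of Beck's freezing argument \cite{Beck}.

\begin{lem}\label{lem_repair}
Attach independent random variables to the centers. For each $\Lambda_0$, consider an event of negligible probability that depends on the variables in $\Lambda$. One can modify the variables within distance $Cs^{-2}$ of an $s$-sparse set so that none of these events occurs.
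\end{lem}
\begin{proof}
Let $p$ bound the probabilities. Mark a fixed point of $\Lambda_0$ if, for some (possibly empty) set of boxes of $\Lambda$, resampling these boxes gives the event a conditional probability larger than $\sqrt p$. This depends only on the variables in $\Lambda$, and has probability at most $C\sqrt p$. Now resample the sets $\Lambda$ of all marked boxes. Every event has conditional probability at most $\sqrt p$, and the Lov\'asz local lemma applies.
\end{proof}

\section{Good states}\label{sec_states}
A \emph{state} at scale $s$ consists of a thick set $X$, a real potential $V$ and, for each $x\in X$, a number $b_x$ and a function $F_x$ from $\R$ to potentials on $S_x$. We require that $|F_x'-A^0|\le\lambda^{1/2}$, that $F'_x$ be $\lambda^{-1/2}$-Lipschitz, and that
\[
V|_{S_x}=\E F_x(b_x+\sqrt s\,\mathsf Z),
\]
where $\mathsf Z$ is a standard Gaussian variable. Thus $s$ is the variance that remains to be revealed. Put $A_x=\E F_x'(b_x+\sqrt s\,\mathsf Z)$ and $\cA(Y)_x=A_xY_xA_x$. By (T2), the state determines for $\im z>0$ a solution of
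\begin{equation}\label{dyson}
G=(V-P-z-\Sigma)^{-1},\qquad\Sigma_x=sA_xG_{xx}A_x\quad(x\in X).
\end{equation}

Suppose that this solution extends to $z=E$, with $G_{xx}$ close to $m$. Define the \emph{frames} $\rho_x=\im\wh G_{xx}$ and $\wh A_x=J_x^{\mathsf T}A_xJ_x$, which are bounded and have bounded inverses. Put
\[
K_{xy}=\sqrt s\,\rho_x^{-1/2}\wh G_{xy}\wh A_y\rho_y^{1/2},\qquad\omega_x=(\rho_x^{1/2}\wh A_x\rho_x^{1/2})^2 .
\]
We have $\im\wh\Sigma_x=s\wh A_x\rho_x\wh A_x+O(s^2)$, so \eqref{ward} becomes
\begin{equation}\label{kraus}
\sum_yK_{xy}K_{xy}^*=1+O(s),\qquad\sum_xK_{xy}^*\omega_xK_{xy}=\omega_y+O(s).
\end{equation}
For a family $f=(f_x)_{x\in X}$ of complex $2d\times2d$ matrices, set
\[
\|f\|^2=\sum_{x\in X}|\omega_x^{1/2}f_x|^2,\qquad\cD(f)=\frac12\sum_{x,y\in X}\big|\omega_x^{1/2}(f_xK_{xy}-K_{xy}f_y)\big|^2 .
\]

Let $a=1/100$. The state is \emph{good} with parameters $(\kappa,L,N,\gamma,D)$ if, for every $E\in I$, the solution of \eqref{dyson} extends analytically to $E$, the corresponding operator is admissible, and for $x,y\in X$:
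\begin{enumerate}[(G1)]
\item $|V-2d|\le\kappa$ on $S_x$, $|G_{xx}-m|\le\kappa$, and $|G_{xy}|\le L(1+|x-y|)^{-a}$;
\item $\sum_y|G_{xy}|^4\le N$;
\item $s\|\cS\|\le\kappa$;
\item $\cD(f)\ge\min_h\{\gamma\|f-h\|^2+Ds^{-1}\|\nabla h\|_2^2\}$ for all $f$, where $h$ ranges over scalar functions on the whole of $\cC$.
\end{enumerate}
The parameters are \emph{in range} if
\[
\kappa\le\kappa_0,\quad L\le s_0^{-1},\quad s^{-3/5}\le N\le s^{-2/3},\quad s_0^{3\eps}\le\gamma\le1,\quad1\le D\le2 .
\]
A \emph{loss} $\tau$ replaces them by $(\kappa+\tau,L+\tau,(1+\tau)N,(1-\tau)\gamma,(1-\tau)D)$.

Errors on $\cD(h+g)$, with $h$ scalar, will be measured by
\[
\cN(h,g)=s\|[h,G]\|_\HS^2+\|g\|^2+s^{-1}\|\nabla h\|_2^2 .
\]
The first term is comparable to $\cD(h)$, and $\cD(g)\le C\|g\|^2$. Hence, if $h$ is the minimizer in (G4),
\begin{equation}\label{ND}
\cN(h,f-h)\le C\gamma^{-1}\cD(f).
\end{equation}
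Changing the frames by $O(\mu)$, or $G$ as in Lemma~\ref{lem_basic}(iii), changes $\cD(h+g)$ by $O(\mu)\cN(h,g)$.

\begin{lem}[Stability]\label{lem_stab}
Consider a state and an energy $E$. Suppose that $V-P-E-\Sigma^{\rm in}$ is admissible and that its inverse satisfies $|G_{xx}-m|\le2\kappa_0$, $s\|\cS\|\le2\kappa_0$ and $|\Sigma_x^{\rm in}/s-A_xG_{xx}A_x|\le\mu\le s^{5\eps}$ on $X$. Then the solution of \eqref{dyson} extends analytically to $E$, and $|\Sigma_x-\Sigma_x^{\rm in}|\le s^{1-3\eps}\mu$.
\end{lem}
\begin{proof}
The derivative of the map $\Sigma\mapsto(sA_xG_{xx}A_x)_x$ is $\cB=s\cA\cS$. It has norm at most $C\kappa_0$ on $\ell^2$, norm at most $C$ on $\ell^\infty$, and a negligible tail beyond distance $s^{-2}$. So $\|\cB^n\|_\infty\le(Cns^{-2})^d(C\kappa_0)^n+o(1)\le\frac12$ for $n=\lceil3d\log s/\log(C\kappa_0)\rceil$. If $\kappa_0$ is small in terms of $\eps$, it follows that $\sum_j\|\cB^j\|_\infty\le s^{-\eps}$.

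In the norm $\|Y\|_*=\sum_{j\ge0}\|\cB^jY\|_\infty$, the operator $\cB$ contracts by a factor $1-s^\eps$. In the variable $Y=(\Sigma-\Sigma^{\rm in})/s$, the non-linear remainder is analytic and $O(\|Y\|_\infty^2)$. The map is therefore a contraction of the ball $\|Y\|_*\le s^{-3\eps}\mu$ into its interior. As the torus is finite, this remains true for complex $z$ near $E$. The iteration preserves $\im\Sigma\ge0$ when $\im z\ge0$, so its limit is the solution given by (T2).
\end{proof}

Inactive regions may carry very narrow resonances, so $G$ is not Lipschitz in $E$ with a useful constant. The following substitute is enough.

\begin{lem}\label{lem_var}
Consider a good state with parameters in range. Let $\wt G$ be the inverse of $V-P-E-\Sigma(E)$, or of its Dirichlet restriction to a union of stars whose boundary edges join active stars. For $x,y\in X$, the functions $\Sigma_x$ and $\wt G_{xy}$ have total variation at most $s^{-C}$ on $I$.
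\end{lem}
\begin{proof}
Let $\psi$ be a column of $\wt G$ indexed by a site of $S_x$, considered on all sites. We claim that $\int_I\|\psi\|_2^2dE\le s^{-C}$. On active stars, use Lemma~\ref{lem_basic}. Let $U$ be the union of the stars of a class at $d_X$-distance zero, let $U_0$ be its active part, and let $G^U=((V-P)|_U-E-i\one_{U_0})^{-1}$. Then $\psi|_U=G^U\varphi$, where $\varphi$ is supported in $U_0$ and is controlled by the values of $\psi$ on active stars. Moreover,
\[
\int\|G^U\one_{U_0}\|_\HS^2\,dE=\int\im\tr G^U\,dE\le\pi|U| .
\]
Summing over $U$ with the exponential decay proves the claim.

Now $\partial_E\wt G=\wt G^2+\wt G(\partial_E\Sigma)\wt G$ and $\partial_E\Sigma=s(1-\cB)^{-1}\cA(((G^2)_{xx})_x)$, where the squares are taken on all sites. By the Neumann series, the kernel of $(1-\cB)^{-1}$ is bounded by $s^{-C}e^{-s^2|x-y|}$, uniformly in $E$. The lemma follows from the claim.
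\end{proof}

We now state the three steps of the induction. In the first two, the given state is good with parameters in range.

\begin{prop}[Revealing]\label{prop_step}
Let $\delta=s^{1/50}$ and $s'=(1-\delta)s$. Let $(\xi_x)_{x\in X}$ be independent centered Gaussian variables of variance $\delta s$. One can modify them within distance $Cs^{-2}$ of an $s$-sparse set so that all $|\xi_x|\le\sqrt s$ and the state at scale $s'$ defined by $b+\xi$ is good. Up to a loss $\delta s^{1/300}$, its parameters are
\[
\big(\kappa,\ L,\ \max\{(1+C_1\delta(1-\gamma))N,\ s'^{-3/5}\},\ (1+\delta(1-\gamma))\gamma,\ D\big),
\]
where $C_1\ge1$ does not depend on $\eps$ or $\kappa_0$.
\end{prop}

The second step involves integers $k_1<k_2<k_3<k_4$, each large in terms of $d$ and of the previous ones. Let $r\ge s_0^{-3}$. A \emph{core} is a set of at most $r^{d+1/2}$ centers, of diameter at most $r^{k_3+1}$. Its \emph{buffer} is the set of the other active centers within distance $r^{k_1}$ of it. Its \emph{zone} is its $r^{k_3}$-neighbourhood.

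\begin{prop}[Clearing]\label{prop_clear}
Let $s$ and $\sigma$ be within a factor $2$ of $r^{-k_4}$ and $r^{-k_2}$. Consider cores at mutual distances at least $s^{-3}$. Assume that $X$ minus the zones is thick, and that in the zones $X$ agrees with a set $X_0$ satisfying $d_{X_0}(x,y)\ge\frac12|x-y|-r$. On the active stars of the zones, let $V'$ be
\begin{itemize}
\item an arbitrary real potential on the cores;
\item $F_x(b'_x+\xi_x)$ on the buffers, where $|b_x'-b_x|\le\sigma^{2/5}$ and $\xi_x$ has variance $\sigma$;
\item $F_x(b_x+\xi_x)$ elsewhere, where $\xi_x$ has variance $s$.
\end{itemize}
The $\xi_x$ are independent centered Gaussian variables. Each core has a failure event of negligible probability, depending only on the $\xi_x$ of its zone, with the following property. If the zones of the cores that do not fail are made inactive and given the potential $V'$, then the state remains good, with loss $1/r$.
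\end{prop}

\begin{prop}[Initial state]\label{prop_init}
There are a $\sigma$-field $\cG_0$, $\cG_0$-measurable functions $F_x^{\rm true}$, and independent Brownian motions $(B_x)_{x\in\cC}$ independent of $\cG_0$, such that the potential equal to $F_x^{\rm true}(B_x(s_0))$ on each $S_x$ has the law of $2\beta/W$. There is also a $\cG_0$-measurable good state at scale $s_0$, with $X=\cC$, $b=0$ and parameters
\[
\big(\kappa_0/2,\ 1/(2s_0),\ s_0^{-3/5},\ s_0^{2\eps},\ 2\big),
\]
such that $F_x=F_x^{\rm true}$ on $[-\lambda^{0.9},\lambda^{0.9}]$, except within distance $Cs_0^{-2}$ of a $\cG_0$-measurable $s_0$-sparse set.
\end{prop}

\section{Revealing the potential: proof of Proposition~\ref{prop_step}}\label{sec_step}
\subsection{Brackets}
Let $G(t)$ be a complex symmetric block matrix of size at most $s^{-C}$, with blocks of bounded size, which solves
\begin{equation}\label{sde}
dG=-\sum_zGA_zG\,dB_z+G\Theta G\,dt .
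\end{equation}
Here $A_z(t)$ is bounded, symmetric and supported in the block $z$, and $\Theta$ is block diagonal. Put $T_{xy}=|G_{xy}|^2$ and $N_x=\sum_yT_{xy}^2$. Assume that
\[
\|G\|\le C/s,\qquad\|G_{x\cdot}\|_2^2\le C/s,\qquad N_x\le2N\le2s^{-2/3},\qquad|\Theta_z|\le Cs^{1/6}.
\]

\begin{lem}\label{lem_bracket}
\begin{enumerate}[(i)]
\item For a matrix $Z$, put $\mu^z_x=s|G_{xz}||(ZG)_{xz}|$. Then
\[
\sum_z\big(\|\mu^z\|_2^2+s\|\mu^z\|_{6/5}^2\big)\le Cs^{1/6}\|Z\|_\HS^2 .
\]
\item The brackets of $G_{xy}$, $G_{x\cdot}$, $s\cS$ and $N_x$ grow at rates at most $CN$, $Cs^{-2}$, $Cs^{-5/6}$ and $Cs^{-14/15}N^2$ respectively.
\item The drift of $\cS$ has norm at most $C\|\cS\|^2+Cs^{1/6-2}$. With $v=T_{x\cdot}$, the drift of $N_x$ is at most $C\langle v,Tv\rangle+CN^{3/4}s^{1/6-5/4}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The row $(ZG)_{x\cdot}$ has $\ell^2$ norm at most $Cs^{-1}\|Z_{x\cdot}\|_2$ and $\ell^\infty$ norm at most $Cs^{-1/2}\|Z_{x\cdot}\|_2$. So
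\[
\sum_z\|\mu^z\|_2^2\le s^2\sum_x\|G_{x\cdot}\|_4^2\|(ZG)_{x\cdot}\|_4^2\le Cs^{2-1/3-3/2}\|Z\|_\HS^2 .
\]
By interpolation, $\|G_{z\cdot}\|_3^2\le Cs^{-5/9}$. H\"older's inequality then gives
\[
s\sum_z\|\mu^z\|_{6/5}^2\le Cs^{3-5/9}\|ZG\|_\HS^2\le Cs^{4/9}\|Z\|^2_\HS .
\]

(ii) The first two rates are immediate. The coefficient of $dB_z$ in $\cS(Y)_x$ is
\[
-(GYG)_{xz}A_zG_{zx}-G_{xz}A_z(GYG)_{zx}.
\]
Apply (i) to $Z=GY$ and $Z=GY^{\mathsf T}$. The adjoint has the same form.

For $N_x$ the rate is at most $C\sum_zv_z|(Gw)_z|^2$, where $w_y=|G_{xy}|^2G_{xy}^*$. Let $U=\{y:v_y>\theta\}$. Then $|U|\le2N/\theta^2$, so $\sum_{z\in U}T_{yz}\le2N/\theta$ for every $y$. By the Schur test, $\|\one_UT\|\le C(N/\theta s)^{1/2}$. By Cauchy--Schwarz, the terms with $z\in U$ or $y\in U$ contribute at most $CN\langle v,\one_UTv\rangle$. The others contribute at most $C\theta\|G\|^2\theta N$. The rate is thus at most
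\[
CN^2s^{-1}\big((sN/\theta)^{1/2}+\theta^2/(sN)\big).
\]
Take $\theta=(sN)^{3/5}$ and use $sN\le s^{1/3}$.

(iii) The It\^o term of $\cS$ is $\cS\cA\cS$, and that of $N_x$ is at most $C\sum_{y,z}T_{xy}T_{xz}T_{zy}$. The rows of $G\Theta G$ have $\ell^2$ norm $O(s^{1/6-3/2})$ and $\ell^4$ norm $O(s^{1/6-5/4})$.
\end{proof}

\subsection{One box and one energy}
Fix $E$ and a box $\Lambda_0$. For $z\in\Lambda\cap X$ and $0\le t\le\delta s$, put on $S_z$ the potential $\E_{\mathsf Z}F_z(b_z+B_z(t)+\sqrt{s-t}\,\mathsf Z)$, where $B_z$ is a Brownian motion with $B_z(\delta s)=\xi_z$. This potential is a martingale, with differential $A_z(t)dB_z$. Replace $\Sigma_z$ by $(1-t/s)\Sigma_z$, and change nothing outside $\Lambda$. The restriction $G(t)$ of the resolvent to $\Lambda\cap X$ solves \eqref{sde}, with
\[
\Theta_z=A_z(t)G_{zz}(t)A_z(t)-A_zG_{zz}(0)A_z .
\]
Let $\Delta=G(t)-G(0)$, and let $\cN^\Lambda$ be $\cN$ with all sums restricted to $\Lambda$. We stop when one of the following bounds is about to fail:
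\begin{equation}\label{stop}
\begin{gathered}
|B_z|\le\sqrt s,\qquad|\Delta_{xy}|\le s^{1/6},\qquad\|\Delta_{x\cdot}\|_2\le\delta^{1/4}s^{-1/2},\qquad N_x\le2N,\\
s\|[h,\Delta]\|_\HS^2\le\delta^{1/2}\cN^\Lambda(h,0)\quad\text{for all }h .
\end{gathered}
\end{equation}
Until then the operator is admissible, $|A_z(t)-A_z|\le Cs^{1/4}$, and Lemma~\ref{lem_bracket} applies. By (T1), the estimates below hold outside an event of negligible probability. They are strictly stronger than \eqref{stop}, so the process is not stopped.

\emph{Entries, rows and $\cS$.} The brackets of $B_z$, $\Delta_{xy}$ and $\Delta_{x\cdot}$ are $O(\delta s)$, $O(\delta s^{1/3})$ and $O(\delta/s)$. The integrated drifts of the last two are $O(\delta s^{1/6})$ and $O(\delta s^{-1/3})$. This improves the first three bounds. By \eqref{schur}, $s\|\cS(t)\|\le\kappa+C\delta^{1/4}$. Hence
\begin{equation}\label{Sloc}
s\|\cS(t)-\cS(0)\|\le C\delta\kappa^2+C\delta^{3/2}+Cs^{1/12}.
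\end{equation}

\emph{Fourth moments.} For scalar $v\ge0$, let $c_{xy}=|\omega_x^{1/2}K_{xy}|^2$. By \eqref{kraus} and (G4),
\[
\sum_{x,y}c_{xy}v_xv_y=(1+O(s))\|v\|^2-\cD(v)\le(1-\gamma+Cs)\|v\|^2+\max_h\big\{2\gamma\langle v,h\rangle-\gamma\|h\|^2-s^{-1}\|\nabla h\|_2^2\big\}.
\]
By (T5), the maximum is at most $Cs\|v\|_{6/5}^2$, plus a contribution of the mean of $h$. This contribution vanishes as $M\to\infty$, because the Poincar\'e inequality gives $\gamma\|h\|^2\ge M^{-2}\|h\|^2\ge cM^{d-2}\mathrm{mean}(h)^2-C\|\nabla h\|^2_2$.

Take $v=T_{x\cdot}(t)$. Then $\|v\|^2_{6/5}\le\|v\|_1^{4/3}\|v\|_2^{2/3}\le Cs^{-4/3}N^{1/3}$. Also $sT_{xy}(0)\le Cc_{xy}+Cs\one_{x=y}$ and $s\|T(t)-T(0)\|\le C\delta^{1/4}$. Since $N\ge s^{-3/5}$, we get
\[
s\langle v,T(t)v\rangle\le C(1-\gamma+\delta^{1/4}+s^{1/15})N .
\]
With Lemma~\ref{lem_bracket}, this gives
\begin{equation}\label{Nloc}
N_x(t)\le\big(1+C_1\delta(1-\gamma)+C\delta^{5/4}+s^{1/30}\big)N .
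\end{equation}

\emph{The form.} Define $K(t)$ from $G(t)$, keeping the initial frames and the factor $\sqrt s$. Let $\cD^\Lambda_t$ be the associated form, summed over $x\in\Lambda_0$ and $y\in\Lambda$. We regard $\cD_t^\Lambda(h+g)$ and $s\|[h,\Delta]\|_\HS^2$ as Hermitian forms on the space of pairs $(h,g)$ modulo constants, with squared norm $\cN^\Lambda$.

Consider the coefficient of $dB_z$ in either form, evaluated at $(h,g)$ and $(h',g')$. Subtract from $h'$ its mean on $\Lambda$, and expand in matrix entries. Up to conjugation and exchange of $x$ and $y$, we obtain boundedly many terms
\[
s\,\alpha_z\sum_{x,y}\overline{f_x'}\,G_{xz}Z_{xy}G_{yz}.
\]
Here $f'$ is an entry of $h'+g'$, the $G$'s stand for entries of the blocks, $\alpha_z$ is bounded, and $Z$ does not depend on $z$. Moreover,
\[
|Z_{xy}|\le C(|G_{xy}(0)|+|\Delta_{xy}|)(|h_x-h_y|+|g_x|+|g_y|),\qquad\text{so}\qquad s\|Z\|_\HS^2\le C\cN^\Lambda(h,g).
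\]
By (T5), each term is at most $C(\|\mu^z\|_2+\sqrt s\|\mu^z\|_{6/5})\cN^\Lambda(h',g')^{1/2}$. By Lemma~\ref{lem_bracket}(i), both forms have bracket $O(\delta s^{1/6})$. Their martingale parts are therefore at most $s^{1/12}\cN^\Lambda$.

By the Leibniz rule for $[h,\cdot]$, the drift of $s\|[h,\Delta]\|^2_\HS$ is $O(\cN^\Lambda/s)$. This improves the last bound of \eqref{stop}.

The coefficient of $dB_z$ in $K_{xy}$ is $-s^{-1/2}K_{xz}(1+O(s^{1/4}))K_{zy}$, the middle factor depending only on $z$. Write $C_{xy}=f_xK_{xy}-K_{xy}f_y$ and
\[
\cI(f)=\frac12\sum_{x,y,z}\big|\omega_x^{1/2}(C_{xz}K_{zy}+K_{xz}C_{zy})\big|^2 .
\]
Let $\cI_t^\Lambda$ be this sum for $K(t)$, over $x\in\Lambda_0$ and $y,z\in\Lambda$. The Leibniz rule shows that the drift of $\cD_t^\Lambda$ is $s^{-1}(\cI_t^\Lambda+O(s^{1/6})\cN^\Lambda)$. By \eqref{stop}, $|\cI_t^\Lambda-\cI_0^\Lambda|\le C\delta^{1/4}\cN^\Lambda$. Hence
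\begin{equation}\label{Dloc}
|\cD^\Lambda_{\delta s}-\cD_0^\Lambda-\delta\cI_0^\Lambda|\le C\delta^{5/4}\cN^\Lambda .
\end{equation}

\subsection{All boxes and all energies}
When all $|\xi_z|\le\sqrt s$, the resolvent identity shows that $G(\delta s)$ and the frames are $s^{-C}$-Lipschitz functions of $(E,G(0))$. By Lemma~\ref{lem_var}, this pair describes a curve of length at most $s^{-C}$. A union bound over $s^{-C}$ energies thus gives \eqref{stop}--\eqref{Dloc} at time $\delta s$ for all $E\in I$, with additional errors $O(s)$. The failure of these estimates is an event of negligible probability that depends only on $(\xi_z)_{z\in\Lambda}$. We remove all such events by Lemma~\ref{lem_repair}.

Let $G^+$ be the resolvent with the new potential everywhere and with self-energy $(1-\delta)\Sigma$. By Lemma~\ref{lem_basic}(ii), its rows in $\Lambda_0$ are those of $G(\delta s)$, up to negligible errors that decay exponentially. The sets $\Lambda$ have bounded overlap. So \eqref{Nloc} holds for $G^+$, and \eqref{Sloc} gives $s'\|\cS^+\|\le\kappa+C\delta^{3/2}$ if $\kappa_0$ is small. Summing \eqref{Dloc}, and including the factor $s'/s$, we get
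\begin{equation}\label{Dglob}
\cD^+=(1-\delta)(\cD+\delta\cI)+O(\delta^{5/4})\cN .
\end{equation}

We now bound $\cI$ from below. Put $p_z=\sum_yC_{zy}K_{zy}^*$ and $q_z=-\omega_z^{-1}\sum_xK_{xz}^*\omega_xC_{xz}$. The first variation of $\cD$ shows that its self-adjoint operator for $\|\cdot\|$ is $\cL f=\frac12(p+q)$. Expanding the square and using \eqref{kraus},
\[
\cI(f)=(2+O(s))\cD(f)-\re\langle p,q\rangle\ge(2+O(s))\cD(f)-\|\cL f\|^2 .
\]
Since $0\le\cL\le C$, we have $\cL-\delta\cL^2=(1+O(\delta^2))\cL(1+\delta\cL)^{-1}$. By (G4),
\[
\langle f,\cL(1+\delta\cL)^{-1}f\rangle=\min_{f'}\Big\{\cD(f')+\frac{\|f-f'\|^2}\delta\Big\}\ge\min_h\Big\{\frac{\gamma}{1+\delta\gamma}\|f-h\|^2+\frac Ds\|\nabla h\|_2^2\Big\}.
\]
By \eqref{Dglob} and \eqref{ND}, $\cD^+(f)$ is at least $1+\delta-C\delta^{5/4}/\gamma$ times this quantity. This is (G4) at scale $s'$ with the announced parameters, up to a loss $C\delta s^{1/200-3\eps}$.

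Finally, $(1-\delta)\Sigma$ solves the new equation \eqref{dyson} with an error $\mu\le Cs^{1/6}$. By Lemma~\ref{lem_stab}, the exact solution differs from it by at most $s^{1+1/7}$. By Lemma~\ref{lem_basic}(iii), passing to it and updating the frames costs a loss $O(s^{1/7-1/10})$. In total the entries have changed by $O(s^{1/7})$, and they are exponentially small beyond distance $s^{-2}$, so $L$ increases by $O(s^{1/7-2a})$. The sum of all these losses is less than $\delta s^{1/300}$. \qed

\section{Clearing a core: proof of Proposition~\ref{prop_clear}}\label{sec_clear}
We first treat a single core. Let $X'$ be $X$ minus the zone. Let $G'$ be the resolvent with potential $V'$ in the zone and with $\Sigma$ restricted to $X'$. We declare failure if some $|\xi_x|$ exceeds the power $2/5$ of its variance.

\subsection{Shells}
Let $\phi=d_{X_0}(\text{core},\cdot)$. The \emph{shell} at level $\theta$ is the set of endpoints of the edges leaving $\{\phi\le\theta\}$. If $\chi$ is the indicator of $\{\phi>\theta\}$, then $[P,\chi]$ is supported on the leaves of the shell, and these are active in $X$. Put $n=\lceil r^{d+1}\rceil$ and $\ell=r^{(d+3)/a}$. The \emph{inner shells} are those at levels $3j\ell$, $1\le j\le n$. We choose $k_1$ so that they lie in the buffer. The \emph{outer shell}, at level $r^{k_1}+2$, lies outside the buffer and within distance $3r^{k_1}$ of the core.

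For a subset $\cJ$ of the buffer, define $G^\cJ$ like $G'$, but with the old potential $V$ on the core and on $\cJ$. It is obtained from $G$ by perturbations of size $O(\sigma^{2/5})$ on the buffer and $O(s^{2/5})$ on the zone. We have $|G_{xy}|\le L\le r$. So, if $k_2$ and $k_4$ are large, the Neumann series gives
\begin{equation}\label{GJ}
|G_{xy}^\cJ-G_{xy}|\le n^{-2}\qquad(x,y\in X).
\end{equation}

Let $\mathbf e$ be a unit vector on the leaves of one star of the outer shell. Put
\[
\Phi=\im\langle\mathbf e,G'\mathbf e\rangle,\qquad\psi=(1+\Phi)^{-1/2}G'\mathbf e,\qquad t=r^{k_2+2dk_1}.
\]
The \emph{flux} of a vector $\psi$ is $\sum_{x\in X'}\langle\psi,\im\Sigma_x\,\psi\rangle$. Here it is at most $1$.

\begin{lem}\label{lem_shell}
Outside an event of negligible probability, the following holds for all $E$, all $\mathbf e$ and all potentials on the core. There is an inner shell on which $|\wh\psi_z|\le t$ for every center $z$.
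\end{lem}
\begin{proof}
Otherwise there is a set $\cJ$, with one center in each inner shell, on which $|\wh\psi_z|>t$. Fix $\cJ$ and condition on $(\xi_x)_{x\notin\cJ}$. The points of $\cJ$ are $\ell$-separated. By (G1) and \eqref{GJ}, the matrix $\wh G^\cJ_{\cJ\cJ}$ has norm at most $C$ and imaginary part at least $c$.

Eliminate the centers of $\cJ$. The change of potential on $S_z$ becomes a matrix $\Pi_z(\xi_z)$ on the leaves. Its derivative is close to the invertible matrix $J_z^{\mathsf T}A^0J_z$, so
\begin{equation}\label{bilip}
c|\xi-\xi'||v|\le|(\Pi_z(\xi)-\Pi_z(\xi'))v|\le C|\xi-\xi'||v| .
\end{equation}
Outside the centers of $\cJ$ we have $\psi=\psi^1+(1+\Phi)^{-1/2}G^\cJ\mathbf e$, where $\psi^1=G^\cJ(\varphi+\varsigma)$. The source $\varphi$ is supported on the active stars of the core, and $\varsigma_z=-\Pi_z(\xi_z)\wh\psi_z$ on $\cJ$. The vector $\psi^1$ has flux $O(1)$, and it differs from $\psi$ by $O(r)$ on the leaves of $\cJ$. By \eqref{coercive}, its norm on $X'$ is $O(s^{-1/2})$. We have no bound on $\varphi$.

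We next make the dependence on $E$ algebraic. Let $U$ be the union of the stars within $d_{X'}$-distance $2$ of the core. On $U$ we have $G^\cJ=(H_U-E-\cR(E))^{-1}$, where $H_U$ is real and does not depend on $E$. The matrix $\cR(E)$ is the sum of $\Sigma$ and of the Schur complement of the exterior. It is supported on stars of $X'$, has norm $O(1/s)$, and $\im\cR\ge0$. By Lemma~\ref{lem_var}, there are $s^{-C}$ values $\cR_i$ of this matrix such that each $\cR(E)$ is within $s^{10}$ of one of them. For that value, put
\[
\wt G=(H_U-E-\cR_i)^{-1}.
\]
On the stars of $X$ in $U$ we have $\wt G=G^\cJ+O(s^7)$, and
\[
\wt G(\varphi+\varsigma)=\psi^1+\wt G(\cR_i-\cR)\psi^1=\psi^1+O(s^7).
\]
The flux of $\psi^1$ equals $\langle\psi^1,\im\cR\,\psi^1\rangle$. It follows that $\langle\varphi+\varsigma,\im\wt G(\varphi+\varsigma)\rangle\le C$. Since $\im\wt G\ge0$, the vector $\im\wt G(\varphi+\varsigma)$ has norm $O(1)$ on $\cJ$. With $\cJ$ standing for its leaves, define
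\[
\varsigma^*=-(\im\wt G_{\cJ\cJ})^{-1}(\im\wt G\,\varphi)_\cJ,\qquad\psi^*=\big(\wt G(\varphi+\varsigma^*)\big)_\cJ .
\]
Then $\|\varsigma-\varsigma^*\|_2\le C$ and $|\wh\psi_z-\psi_z^*|\le Cr$. Let $\xi'_z$ be the point of $(r/t)\Z$ nearest to $\xi_z$. We obtain
\begin{equation}\label{alg}
|\Pi_z(\xi_z')\psi_z^*+\varsigma_z^*|^2<C(r/t)^2|\psi_z^*|^2\qquad\text{for all }z\in\cJ .
\end{equation}

For fixed $i$, the vectors $\psi^*$ and $\varsigma^*$ are linear in $\varphi$ and rational in $E$, of degree at most $s^{-C}$. As functions of $(E,\varphi)$, they do not depend on $(\xi_z)_{z\in\cJ}$. After clearing denominators, \eqref{alg} is, for each $z$ and each grid point, a polynomial inequality in $O(r^{d+1/2})$ real variables. By (T3), these polynomials have at most $s^{-Cr^{d+1/2}}$ sign patterns. For a given pattern and a given $z$, the grid points satisfying \eqref{alg} lie in an interval of length $Cr/t$, by \eqref{bilip}.

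Sum over $i$, over the patterns and over $\cJ$. The buffer has at most $r^{dk_1+d+1}$ centers, so the probability is at most
\[
s^{-Cr^{d+1/2}}\Big(r^{dk_1+d+1}\frac{Cr}{t\sqrt\sigma}\Big)^n\le s^{-Cr^{d+1/2}}2^{-n}\le e^{-r}.\qedhere
\]
\end{proof}

\subsection{The effect of the core}
Assume that there is no failure. Let $\chi$ be the cutoff of the shell given by Lemma~\ref{lem_shell}. Then
\[
\chi G'\mathbf e=G^\emptyset\big(\mathbf e-[P,\chi]G'\mathbf e\big).
\]
So $G'\mathbf e$ is at most $r^{C_2}(1+\Phi)^{1/2}$ on the outer shell. Here and below, $C_2$ denotes exponents that depend on $k_1,k_2$ but not on $k_3,k_4$. As $\Phi\le|\langle\mathbf e,G'\mathbf e\rangle|$, all entries of $G'$ between leaves of the outer shell are at most $r^{C_2}$.

Now let $\chi$ be the cutoff of the outer shell, and let $G^\circ$ be $G^\cJ$ with $\cJ$ the whole buffer. Two geometric resolvent identities give, on $X'\times X'$,
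\[
G'=G^\circ-G^\circ\big([P,\chi]\chi+[P,\chi]G'[P,\chi]\big)G^\circ .
\]
Moreover $G^\circ=G+G\mathsf TG$, where $\mathsf T$ is supported in the zone and $\|\mathsf T\|\le Cs^{2/5}$. Hence, for $k_4$ large,
\begin{equation}\label{ww}
|G'_{xy}-G_{xy}|\le w_xw_y,\qquad w_x=r^{C_2}\sum_{z\in\text{outer shell}}|G_{xz}|+s^{1/6}\sum_{z\in\text{zone}\cap X}|G_{xz}| .
\end{equation}
On $X'$ we have
\[
w_x\le r^{C_2}\dist(x,\text{core})^{-a},\qquad\|w\|_2^2\le r^{C_2}/s,\qquad\|w\|_4^4\le r^{C_2}N .
\]
Since $\dist(x,\text{core})\ge r^{k_3}$, we can choose $k_3$ so that $r^{C_2}w_x\le r^{-10}$ for every exponent $C_2$ that occurs. Then (G1) and (G2) hold for $G'$ with loss $r^{-2}$. The Hilbert--Schmidt norm of the change of $s\cS$ on $X'$ is at most
\[
Cs\big(\langle w^2,Tw^2\rangle+\|w\|_4^8\big)^{1/2}\le r^{C_2}s^{1/6},
\]
which gives (G3).

For (G4), take $f$ on $X'$. Let $h$ realize the minimum in (G4) for the set $X'$, and let $g=f-h$. Extend $f$ to $X$ by $f=h$ in the zone. Then $\cD(f)$ is at least this minimum. Let $\cD'$ be the form of $G'$ with the old frames. For every constant $\alpha$,
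\[
\big(\cD'(f)^{1/2}-\cD(f)^{1/2}\big)^2\le C\sum_{x\in X}l_x|f_x-\alpha|^2,
\]
where $l_x=1$ in the zone, and $l_x=r^{C_2}w_x^2+s\sum_{z\in\text{zone}}T_{xz}$ on $X'$. We have $l\le r^{-10}$ on $X'$ and $\|l\|_{3/2}\le s^{-2/3}$. Outside a box of side $Cs^{-2}$ around the core, $l$ is negligible and decays exponentially. Let $\alpha$ be the mean of $h$ on that box. By (T5), the right side is at most $Cr^{-10}\|g\|^2+Cs^{-2/3}\|\nabla h\|^2_2$, with sums over that box, up to negligible terms. As $\gamma\ge1/r$, (G4) holds with loss $r^{-2}$.

Consider now all the cores that do not fail. By Lemma~\ref{lem_basic}(ii), each row of the new resolvent is, up to negligible errors, that of the problem with the nearest core alone. The boxes used above are disjoint. So the same bounds hold.

It remains to restore \eqref{dyson}. Replace $\Sigma_x$ by $sA_xG'_{xx}A_x$, which is a change of size $O(sw_x^2)$, and call the resulting resolvent $G''$. The resolvent identity gives
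\[
|G''_{xy}-G'_{xy}|+s\|(G''-G')_{x\cdot}\|_2^2\le Cs\max_x\sum_z|G'_{xz}|^2w_z^2\le r^{C_2}sN\le s^{0.3}.
\]
So (G1)--(G3) suffer a loss that is a positive power of $s$, and Lemma~\ref{lem_stab} applies with $\mu=Cs^{0.3}$. For (G4), use Lemma~\ref{lem_basic}(iii) and \eqref{ND} with $\mu=r^{-10}$, which also covers the change of frames. The total loss is less than $1/r$. \qed

\section{The initial state: proof of Proposition~\ref{prop_init}}\label{sec_init}
In this section $s=s_0$. The symbol $\wt O$ hides powers of $\log(1/\lambda)$. A statement holds \emph{off marks} if it holds except within distance $Cs^{-2}$ of an $s$-sparse set.

\subsection{Conditional independence}
Sample $(u,\mathsf g)$ on the torus as in Lemma~\ref{lem_beta}, with a leaf as root, and let $V^u=2\beta/W$. Put $c_{xy}=We^{u_x+u_y}$. Given $u$, let $\cT$ be a random spanning tree with weights $c$. Let $\phi$ be an independent Gaussian free field with conductances $c$ and $\phi_o=0$. We realize $\zeta=\sqrt c\,\nabla\phi$ as the orthogonal projection of a white noise $w'$ on the edges, independent of $u$.

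By the matrix-tree theorem, the normalizing constants of $\cT$ and $\phi$ cancel the square root in \eqref{udensity}. So, given $\cT$, $\phi$, $\mathsf g$ and the values of $u$ on the leaves, the values at the centers are independent. The density of $u_x$ is proportional to
\begin{equation}\label{gig}
\exp\Big(\nu_xu_x-\frac{\alpha_+e^{u_x}+\alpha_-e^{-u_x}}2\Big),
\end{equation}
where $\nu_x=\deg_\cT(x)-1$, $\alpha_-=W\sum_{y\sim x}e^{u_y}$ and $\alpha_+=W\sum_{y\sim x}(e^{-u_y}+e^{u_y}(\phi_x-\phi_y)^2)$.

Let $\cG_0$ contain all these variables, together with the auxiliary ones introduced below. Resample each $u_x$ from \eqref{gig}, as an increasing function of $B_x(s_0)$. This preserves the law of $u$. The new potential on $S_x$ depends on no other center. We call it $F_x^{\rm true}(B_x(s_0))$, and we let $V^{\rm av}$ be its conditional expectation given $\cG_0$.

Let $\mathsf E$ be a set of edges meeting $n$ vertices. Multiply their weights by $1-\theta$ in \eqref{udensity}. A tree uses at most $n$ of them, so, as in \cite{DSZ10},
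\begin{equation}\label{wardu}
\E\exp\Big(\theta W\sum_{e\in\mathsf E}(\cosh\nabla_eu-1)\Big)\le(1-\theta)^{-n/2},\qquad0<\theta<1 .
\end{equation}
Hence, off marks, $\nabla u/\lambda$, $\zeta$, $w'$ and $\mathsf g$ are $\wt O(1)$, and $\sqrt{\alpha_+\alpha_-}=s^{-1}(1+\wt O(\lambda^2))$.

In the variable $y=(u_x-\frac12\log(\alpha_-/\alpha_+))/\sqrt s$, the density \eqref{gig} is then $e^{-U}$, where $U$ is convex and $U'(y)=y+O(\lambda)$ for $|y|\le C\lambda^{-0.1}$. In this range, the increasing map $\Psi$ that transports the standard Gaussian law to it satisfies
\[
\Psi(y)=y+O(\lambda^{0.9}),\qquad\Psi'=1+O(\lambda^{0.8}),\qquad\Psi''=\Psi'\,(U'(\Psi)\Psi'-y)=O(\lambda^{0.7}).
\]
So the restriction of $F_x^{\rm true}$ to $[-\lambda^{0.9},\lambda^{0.9}]$, extended affinely, satisfies the conditions imposed on $F_x$. The extension changes the mean negligibly.

\subsection{The averaged potential is almost Gaussian}
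Put $\eta=s^{1-\eps}$ and $Q=((H_0-E)^2+\eta^2)^{-1/4}$. Then $\|Q\|^2\le1/\eta$, the diagonal of $Q^2$ is $\wt O(1)$, and the kernel of $Q$ decays exponentially on the scale $1/\eta$. By (T4) and Lemma~\ref{lem_fermi}, integrated over the energy, $\|Q\|_{2\to6}=\wt O(1)$.

\begin{lem}\label{lem_gauss}
We have $V^{\rm av}=2d+\lambda\sum_ew_eA_e+\lambda^2Z_0+R$, where:
\begin{itemize}
\item the $w_e$ are independent standard Gaussian variables indexed by the edges;
\item the $A_e$ are bounded deterministic potentials, supported on the leaves of the stars that meet $e$, and the family $(A_e)$ is $\cC$-periodic;
\item $Z_0$ is a bounded, deterministic and $\cC$-periodic potential;
\item off marks, $R=\wt O(\lambda^2)$ and $\|QR\one_{\Lambda_0}Q\|\le s^{1/(50d)}$ for all $E$.
\end{itemize}
\end{lem}
\begin{proof}
Orient the edges in the positive directions. Let $\tau_e$ be independent inverse Gaussian variables with mean $1$ and shape $W$. Then
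\[
\E e^{-\frac W2(t\tau_e+t'/\tau_e)}=(1+t')^{-1/2}e^{-W(\sqrt{(1+t)(1+t')}-1)} .
\]
Comparing with \eqref{laplace}, we can couple $\tau$ with $\beta$ so that
\[
V^u_x+2\lambda^2\mathsf g_x=\sum_{e\text{ out of }x}\tau_e+\sum_{e\text{ into }x}\tau_e^{-1},
\]
where the $\mathsf g_x$ are i.i.d.\ Gamma$(\frac{d-1}2)$ variables. Write $\tau_e$ as an increasing function of a standard Gaussian variable $w_e$. Off marks, $V^u=2d+\lambda\operatorname{div}w+\wt O(\lambda^2)$, and the error is a local function of the i.i.d.\ field $w$ plus a multiple of the i.i.d.\ field $(\mathsf g_x)$.

A Taylor expansion of \eqref{gig} gives, on $S_x$ and off marks,
\[
V^{\rm av}=V^u+\frac{V_x^u-2d}{2d}A^0+\lambda^2\big(\mathsf p(\nabla u/\lambda,\zeta)+\nu_x\mathsf q\big)+\wt O(\lambda^3).
\]
Here $\mathsf p$ is a fixed quadratic polynomial in the variables of the edges of the star, and $\mathsf q$ is a fixed potential. The terms of order $\lambda$ define the $A_e$, which vanish at the centers.

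Let $\Box$ be the cube of $\Z^d$ centered at $x$, with side of order $\ell=\lambda^{-1/(10d)}$. Let $\Pi$ be the projection on the gradients of functions supported in its interior. We claim that, off marks and on the edges of $S_x$,
\begin{equation}\label{localgauss}
\nabla u/\lambda=\Pi w+O(\ell^{-1/2}),\qquad\zeta=\Pi w'+O(\ell^{-1/2}).
\end{equation}
Indeed, $\operatorname{div}\nabla u=\lambda\operatorname{div}w+\wt O(\lambda^2)$, so $\|\Pi(\nabla u/\lambda-w)\|_2=\wt O(\lambda\ell^{d})$. Off marks, \eqref{wardu} gives $\sum_\Box|\nabla u/\lambda|^2\le|\Box|(1+1/\ell)$, while $\|\Pi w\|_2^2\ge|\Box|(1-C/\ell)$. The harmonic part of $u/\lambda$ in $\Box$ thus has energy $O(|\Box|/\ell)$, and the mean value inequality gives the first claim.

For the second claim, the $c$-harmonic part of $\zeta$ in $\Box$ is, given $u$, a Gaussian vector in a space of dimension $O(\ell^{d-1})$. Its covariance is at most the identity, jointly over disjoint cubes. So its energy is $O(|\Box|/\ell)$ off marks. On $\Box$, the conductance $c$ is constant up to a factor $1+\wt O(\lambda\ell)$, and replacing it by a constant costs $\wt O(\lambda\ell^d)$. This proves \eqref{localgauss}.

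Similarly, given $u$ and the tree outside $\Box$, the probability that an edge $e$ of $S_x$ belongs to $\cT$ lies between its wired and free values in $\Box$. For constant conductances these differ by $\sup|\nabla_eh|^2/\|\nabla h\|_2^2=O(\ell^{-d})$, the supremum being over harmonic functions in $\Box$. So, off marks, the conditional mean of $\nu_x$ is deterministic up to $O(1/\ell)$.

Insert \eqref{localgauss}, truncate the local functions of $w$, $w'$ and $(\mathsf g_x)$ at a power of $\log(1/\lambda)$, and put their means into $Z_0$. Up to $\wt O(\lambda^2\ell^{-1/2})$, the remainder $R$ is a sum of boundedly many fields of size $\wt O(\lambda^2)$. Along each of $O(\ell^d)$ classes of sites spaced by $C\ell$, each of these fields is a martingale difference sequence.

We have $\|\sum_y(Q\one_yQ)^2\|=\wt O(1/\eta)$. By (T1), each class contributes at most $\lambda$ to $\|QR\one_{\Lambda_0}Q\|$, except with negligible probability. This also holds conditionally on distant boxes, so the exceptions are sparse. The total is $O(\ell^d\lambda+\ell^{-1/2})\le s^{1/(50d)}$. An $\eta$-net of energies gives uniformity in $E$.
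\end{proof}

We shall use the following a priori bound. Suppose that $G=(H_0+V_1-E-\Sigma_1)^{-1}$ has norm $O(1/s)$, where $V_1$ is real, $\|QV_1Q\|\le Cs^{\eps/3}$ and $\|\Sigma_1\|\le\eta$. We have $G_0:=(H_0-E-i\eta)^{-1}=Q\mathsf UQ$ with $\mathsf U$ unitary, so
\begin{equation}\label{G1}
G_1:=(H_0+V_1-E-i\eta)^{-1}=Q(\mathsf U+O(s^{\eps/3}))Q .
\end{equation}
Write $G=G_1+G_1\Upsilon G_1+G_1\Upsilon G\Upsilon G_1$, with $\Upsilon=\Sigma_1-i\eta$. This gives
\begin{equation}\label{dom}
\|Q^{-1}GQ^{-1}\|\le Cs^{-\eps},\qquad\sum_y|G_{xy}|^4\le\|G_{x\cdot}\|_2\|G_{x\cdot}\|_6^3\le s^{-3/5}.
\end{equation}

\subsection{Periodic operators}
\begin{lem}\label{lem_per}
Let $Z$ vary in a bounded set of $\cC$-periodic operators of bounded range, with $\im Z\ge0$, such that $G_Z=(H_0-E-sZ)^{-1}$ has norm $O(1/s)$. Then, uniformly as $s\to0$, each entry of $G_Z$ tends to that of $G^0$, and $s\|\cS\|\to0$. The last claim holds for any periodic family of blocks of bounded diameter.
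\end{lem}
\begin{proof}
As $M$ is large, we may work on $\Z^d$. Let $G_Z(k)$ be the Bloch matrix. It suffices to show, for two such operators and a fixed $n\in\Z^d$, that
\[
s\int e^{ik\cdot n}G_Z(k)\otimes G_{Z'}(k+p)\,dk\longrightarrow0\qquad\text{uniformly in }p .
\]
Indeed, these integrals are the entries of the Bloch matrices of $s\cS$. For $Z'=i$ and $p=0$, they also control $G_Z-G_i=sG_Z(Z-i)G_i$.

We have $|G_Z(k)|\le C\sum_b(s+|\cE(k+b)-E|)^{-1}$, where $b$ runs over the dual lattice of $\cC$ modulo $2\pi\Z^d$. By Cauchy--Schwarz, we may restrict the integral to an $O(s)$-neighbourhood of the translates of $\cF$. We may also discard the part lying above a subset of small surface measure. By \eqref{transversal}, we can thus avoid the intersections of distinct translates.

If the distance from $p$ to the dual lattice is much larger than $s$, then \eqref{transversal} shows that the two factors concentrate on disjoint sets. Otherwise we may assume that $p/s$ converges. With $\cE(k)=E+s\tau$, the two factors are asymptotic to $s^{-1}(\tau-z)^{-1}$ and $s^{-1}(\tau-z')^{-1}$ times the projection on a plane wave. The hypotheses imply $\im z,\im z'\ge c$. Hence the integral over $\tau$ vanishes.
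\end{proof}

\subsection{Construction of the state}
Fix $E$ in an $s^{10}$-net of $I$. By Lemma~\ref{lem_per} and Brouwer's theorem, there is a periodic solution $G^\flat$, with $\im G^\flat\ge0$ and entries converging to those of $G^0$, of
\[
G^\flat=\Big(H_0+\lambda^2Z_0-E-\Sigma^\flat-\lambda^2\sum_eA_eG^\flat A_e\Big)^{-1},\qquad\Sigma_x^\flat=sA^0G_{xx}^\flat A^0 .
\]
The last term of the operator is dissipative, has bounded range and lives on the leaves. So Lemma~\ref{lem_basic}(i) and (ii) remain valid in its presence.

Fix a box $\Lambda_0$. For the edges $e$ of $\Lambda$ and $0\le t\le\lambda^2$, add the potential $A_eB_e(t)$, where $B_e$ is a Brownian motion with $B_e(\lambda^2)=\lambda w_e$. Replace the coefficient $\lambda^2$ of $A_eG^\flat A_e$ by $\lambda^2-t$. Use one block for each edge, made of the stars that meet it. These blocks have bounded overlap, and the resolvent solves \eqref{sde} with $\Theta_e=A_e(G(t)-G^\flat)A_e$.

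The bracket of $Q\sum_eA_eB_eQ$ is $\wt O(s^\eps)$. So, up to a negligible probability, \eqref{dom} holds at all times, and Lemma~\ref{lem_bracket} applies with $N=s^{-3/5}$. The martingale part of an entry is at most $s^{0.19}$, and its drift is at most $Cs^{-1}\max|G(t)-G^\flat|$. By Gronwall's lemma, the entries stay within $s^{1/6}$ of those of $G^\flat$. Likewise,
\[
s\|\cS(t)\|\le o(1)+C\int_0^ts\|\cS\|^2dt',
\]
so $s\|\cS(t)\|=o(1)$ up to time $\lambda^2=2ds$.

By Lemma~\ref{lem_repair}, we modify $w$ near a sparse set so that these conclusions hold at the final time, for all boxes and all energies of the net. We also require that $w=\wt O(1)$, and that $V_1=\lambda\sum_ew_eA_e$ satisfy $\|QV_1\one_{\Lambda_0}Q\|\le s^{\eps/3}$. We set $R=0$ on the boxes near the marks of Lemma~\ref{lem_gauss}. By the decay of $Q$, we then have $\|QV_1Q\|\le Cs^{\eps/3}$ and $\|QRQ\|\le Cs^{1/(50d)}$.

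The potential of the state is $V=2d+V_1+\lambda^2Z_0+R$. Off marks, $F_x$ is the affine extension defined above, the negligible change of mean being absorbed in $R$. Near marks, $F_x(b)=V|_{S_x}+A^0b$.

By Lemma~\ref{lem_basic}(ii), the inverse of $V-R-P-E-\Sigma^\flat$ has entries within $2s^{1/6}$ of those of $G^\flat$, and satisfies $s\|\cS\|=o(1)$. By \eqref{dom}, adding $R$ changes the inverse by $QYQ$, with $\|Y\|\le Cs^{1/(50d)-2\eps}$. For $\eps$ small, Lemma~\ref{lem_stab} therefore applies at every $E\in I$, with $\mu=s^{1/(100d)}$. The solution of \eqref{dyson} satisfies (G3), and its entries are within $o(1)$ of those of $G^0$ at bounded distances. It satisfies (G2) by \eqref{dom}. Then (G1) follows from (G2) and the exponential decay.

\subsection{The lower bound on the form}
Let $\wh H=\wh G^{-1}$, which is a bounded operator of bounded range on the leaves. Put $f^l=\rho^{1/2}f\rho^{-1/2}$ and $f^r=\wh Af^l\wh A^{-1}$. Then $\cD(f)$ is comparable to $s\|f^l\wh G-\wh Gf^r\|_\HS^2$. Multiplying by $\wh H$ and using \eqref{ward}, we get
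\[
\cD(f)\ge c\tr(O_f\im\wh G\,O_f^*),\qquad O_f=\wh Hf^l-f^r\wh H .
\]
Write $f=h+g$, with $h$ scalar and $g$ traceless. The right side is a sum of local forms, each of which vanishes on constant scalars. Up to $o(1)(\|g\|^2+\|\nabla h\|_2^2)$, we may thus replace their coefficients by the limits as $\lambda\to0$. The limit is a translation invariant form in $f^l$, whose symbol is comparable to
\[
\mathsf q_p(f)=\int_\cF|\wh H_0(k+p)f\psi_k|^2dk .
\]
Here $\psi_k$ is the plane wave on the leaves of a star, and $\wh H_0$ is the Schur complement of $H_0-E$.

If $\mathsf q_0(f)=0$, then almost every $\psi_k$ is an eigenvector of $f$, because the kernel of $\wh H_0(k)$ is one-dimensional for almost every $k\in\cF$. By Lemma~\ref{lem_fermi}, $f$ is scalar. Hence $\mathsf q_p(f)^{1/2}\ge c|g|-C|p||f|$. On the other hand, $\|\wh H_0(k+p)^{-1}\|\le\max_b|\cE(k+p+b)-E|^{-1}$. With \eqref{transversal}, this gives $\mathsf q_p(f)\ge c|p|^2|f|^2$, where $|p|$ is the distance to the dual lattice. Therefore
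\begin{equation}\label{gap}
\cD(f)\ge c\big(\|g\|^2+\|\nabla h\|^2_2\big).
\end{equation}

By \eqref{gap}, $\cD(f)\ge c\cD(h)\ge cs\|[h,G]\|_\HS^2$. Define $G_1$ and $\Upsilon$ as in \eqref{G1}. Since $\Upsilon$ commutes with $h$, we have $[h,G_1]=(1-G_1\Upsilon)[h,G](1-\Upsilon G_1)$, and so $\cD(f)\ge cs\|[h,G_1]\|_\HS^2$. View $h$ as a function on all sites. Split it as $h_<+h_>$, according to whether the frequency is below or above $\eta$. Put
\[
\mathsf n=\|h_>\|_2^2+\eta^{-2}\|\nabla h_<\|_2^2 .
\]
By \eqref{transversal},
\[
\int|G_0(k)-G_0(k+p)|^2dk\ge c\eta^{-1}\min(1,|p|^2/\eta^2),
\]
so $\|[h,G_0]\|_\HS^2\ge c\,\mathsf n/\eta$. By \eqref{G1}, $\|[h,G_1-G_0]\|^2_\HS=\wt O(s^{2\eps/3})\,\mathsf n/\eta$. To see this for $h_>$, bound the two products separately. For $h_<$, use $[h_<,G_j]=G_j[H_0,h_<]G_j$ and $\|[H_0,h_<]Q\|_\HS=\wt O(\|\nabla h_<\|_2)$. We conclude that
\[
\cD(f)\ge c\|g\|^2+cs^\eps\mathsf n\ge s^{2\eps}\|f-h_<\|^2+2s^{-1}\|\nabla h_<\|_2^2,
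\]
where $h_<$ is now restricted to $\cC$. This is (G4). \qed

\section{Proof of Theorem~\ref{thm_main}}\label{sec_end}
\subsection{The construction}
Put $k=6k_4$, $n_0=2k$, $r_0=s_0^{-3}$, $r_{j+1}=r_j^k$ and $R_j=r_{j+1}^{1/2}$. Let $s_{n+1}=(1-s_n^{1/50})s_n$. Let $\sigma_j$ and $\sigma_j'$ be the first terms of this sequence below $r_j^{-k_2}$ and $r_j^{-k_4}$, and put $\sigma'_{-1}=s_0$.

We start from the state of Proposition~\ref{prop_init}, whose marks are called \emph{fresh marks of level $0$}. We apply Proposition~\ref{prop_step} repeatedly, taking for $\xi_x$ the increment of $B_x$ on $[s_0-s_n,s_0-s_{n+1}]$. The marks created between the scales $\sigma_{j-1}'$ and $\sigma_j'$ are \emph{fresh marks of level $j+1$}. There is one exception to this rule. From scale $\sigma_j$ on, within distance $r_j+r_j^{k_1}$ of a mark of level $j$, we stop reading $B_x$ and use independent copies instead. We do the same wherever $B_x(s_0)$ has already been read.

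At scale $\sigma'_j$, link two marks of level $j$ if their distance is at most $10R_j$. Call a component \emph{small} if it does not contain $n_0+1$ points that are $r_j$-separated, and if no fresh mark of level $j+1$ lies within $10R_j$ of it. Linking at distance $10r_j^{k_3}$ splits a small component into at most $n_0$ groups. The $r_j$-neighbourhood of a group is a core. We apply Proposition~\ref{prop_clear} in $n_0$ rounds, treating one core of each small component in each round. The potential $V'$ is the true one, $F_x^{\rm true}(B_x(s_0))$. If a core fails, one of its marks is declared a fresh mark of level $j+1$. All marks of level $j$ that have not been cleared become marks of level $j+1$.

Let us check the hypotheses of the two propositions.

\emph{Gaussian variables.} Outside its core, the zone of a group has been affected by no repair. On the buffer, $b'_x=B_x(s_0-\sigma_j)$ and the remaining increment is unread. In the rest of the zone, $b_x=B_x(s_0-\sigma'_j)$ and the remaining increment is unread. Since $\sum_{n'\ge n}\sqrt{s_{n'}}\le Cs_n^{0.48}$, we have $|b_x-b_x'|\le\sigma_j^{2/5}$. For the same reason, if the core does not fail, all arguments lie in the interval where $F_x=F_x^{\rm true}$.

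\emph{Thickness.} Suppose that $d_X\ge\alpha|\cdot|-\ell$. Deactivate subsets of balls of radius $\varrho$ at mutual distances at least $R\gg\ell+\varrho$, and call the new set $X'$. In a path from $x$ to $y$, delete successively the portion between the first and the last visit to each slightly enlarged ball. If $n$ balls are met, this leaves $n+1$ pieces. Their end-to-end distances have a sum $\mathsf L\ge\max\{|x-y|-Cn\varrho,(n-1)R/2\}$, and their total length is at least $\alpha\mathsf L-(n+1)\ell$. Hence
\[
d_{X'}(x,y)\ge\big(\alpha-C(\ell+\varrho)/R\big)|x-y|-C(\ell+\varrho).
\]
The losses in $\alpha$ are summable. By induction, during and after the clearing of level $j$,
\begin{equation}\label{thick}
d_X(x,y)\ge\tfrac12|x-y|-r_j^{k_3+2}.
\end{equation}
So $X$ is thick if $k_4\ge10(k_3+2)$. For $X_0$ we take the active set before the first round of level $j$.

\emph{Parameters.} The sum of all losses is at most $\sum_ns_n^{1/50+1/300}+n_0\sum_jr_j^{-1}$, which tends to $0$ as $W\to\infty$. Since $\gamma\le1$, the product of the factors $1+\delta(1-\gamma)$ is at most $2s_0^{-2\eps}$. So $N\le2(2s_0^{-2\eps})^{C_1}s^{-3/5}\le s^{-2/3}$ if $\eps$ is small. The parameters stay in range.

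\subsection{Marks of high level are rare}
Let $x$ be a mark of level $j+1$. Within distance $Cn_0R_j$ of $x$, there is either a fresh mark of level $j+1$, or a family of $n_0+1$ marks of level $j$ that are $r_j$-separated. Iterating, we attach to $x$ a tree whose leaves are fresh marks. The leaves below a mark of level $j$ lie within $r_j/10$ of it. So two leaves of the same level $j$ are at distance at least $r_j/2$.

Condition successively on the steps of the construction, and sum over the polynomially many steps at which each leaf may have been created. A given tree then occurs with probability at most the product, over its leaves, of numbers $p_j$ which are $O(r_j^{-A})$ for every $A$. Let $q_j$ be the sum of these products over the trees rooted at a given point at level $j$. Then $q_0\le p_0$ and
\[
q_{j+1}\le r_{j+1}^dp_{j+1}+(r_{j+1}^dq_j)^{n_0+1}.
\]
By induction, $q_j\le r_j^{-2dk}$. This bounds the probability that a given center is a mark of level $j$.

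\subsection{The spectral measures}
Enlarging $I$ slightly, it is enough to work in its interior. Stop the construction after the clearing of level $J$, on a torus of size $M=M_J$ large enough. By \eqref{laplace}, we can couple the true potential with $2\beta/W$ on $\Z^d$ so that they agree within distance $r_J$ of the origin.

For a site $y$, the entry $G(z)(y,y)$ of the solution of \eqref{dyson} is the Stieltjes transform of a probability measure $\mu_y^J$. Call a measure \emph{regular} if, in the interior of $I$, it lies between $c$ and $C$ times Lebesgue measure. This condition is closed under weak convergence. If $y$ belongs to an active star, then $\mu_y^J$ is regular, by (G1) and analytic continuation to $I$.

With probability tending to $1$, no mark of level $J+1$ lies within $2r_{J+1}$ of the origin. The potential of the state is then, with probability tending to $1$, within $(\sigma_J')^{1/3}$ of the true one on the ball of radius $r_J$. Moreover $\|\Sigma(z)\|\le C\sigma_J'/\im z$. By the Combes--Thomas estimate at fixed $z$, the measure $\mu_y^J$ converges weakly, in probability, to the spectral measure $\mu_y$ of $H_\beta/W$.

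Fix $j<J$. Except with probability $\sum_{i>j}Cr_i^{d(k_3+3)}q_i$, no mark of a level $i>j$ lies within $r_i^{k_3+3}$ of the origin. By \eqref{thick}, the cluster of the origin among inactive sites then has diameter at most $Cr_j^{k_3+2}$. The same holds for its cluster among the sites where $\mu_y^J$ is not regular. This is a closed condition on finitely many measures, so the probability bound passes to the limit $J\to\infty$. Let $j\to\infty$ and use translation invariance. Almost surely, the sites where $\mu_y$ is not regular form finite clusters. This proves (ii), and shows that $I$ lies in the spectrum.

Finally, let $\mathcal H$ be the singular spectral subspace of $H_\beta/W$ in the interior of $I$. It is invariant under $H_\beta$, and its vectors vanish at all regular sites. Suppose that $\mathcal H\ne0$. The set of sites where some vector of $\mathcal H$ does not vanish has finite clusters. Take a point $y$ with maximal first coordinate in one of them, and $\psi\in\mathcal H$ with $\psi(y)\ne0$. All vectors of $\mathcal H$ vanish at $y+e_1$ and at its neighbours other than $y$. But $(H_\beta\psi)(y+e_1)=-W\psi(y)\ne0$, a contradiction. This proves (i). \qed

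\begin{thebibliography}{99}
\bibitem{BGM} E. Bacry, S. Ga\"iffas and J.-F. Muzy. Concentration inequalities for matrix martingales in continuous time. \emph{Probab. Theory Related Fields} 170, 2018.
\bibitem{Beck} J. Beck. An algorithmic approach to the Lov\'asz local lemma. I. \emph{Random Structures Algorithms} 2, 1991.
\bibitem{BDH} A. Black, R. Drogin and F. Hern\'andez. Self-consistent equations and quantum diffusion for the Anderson model. arXiv:2506.06468.
\bibitem{CZ} A. Collevecchio and X. Zeng. A note on recurrence of the vertex reinforced jump process and fractional moments localization. \emph{Electron. J. Probab.} 26, 2021.
\bibitem{DRRZ} M. Disertori, V. Rapenne, C. Rojas-Molina and X. Zeng. Phase transition in the integrated density of states of the Anderson model arising from a supersymmetric sigma model. arXiv:2211.10268.
\bibitem{DS10} M. Disertori and T. Spencer. Anderson localization for a supersymmetric sigma model. \emph{Comm. Math. Phys.} 300, 2010.
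\bibitem{DSZ10} M. Disertori, T. Spencer and M. R. Zirnbauer. Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model. \emph{Comm. Math. Phys.} 300, 2010.
\bibitem{Green} A. Greenleaf. Principal curvature and harmonic analysis. \emph{Indiana Univ. Math. J.} 30, 1981.
\bibitem{HRS} J. W. Helton, R. Rashidi Far and R. Speicher. Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints. \emph{Int. Math. Res. Not.}, 2007.
\bibitem{Klein} A. Klein. Extended states in the Anderson model on the Bethe lattice. \emph{Adv. Math.} 133, 1998.
\bibitem{OAI} OpenAI. Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, September 2026, \url{github.com/openai/math}.
\bibitem{Pou} R. Poudevigne-Auboiron. Monotonicity and phase transition for the VRJP and the ERRW. arXiv:1911.02181.
\bibitem{Sab26} C. Sabot. The $\mathbb H^{2|2}$-model and the Anderson model with Cauchy potential: similarities and a conjectured relation. arXiv:2611.27863.
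\bibitem{ST15} C. Sabot and P. Tarr\`es. Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model. \emph{J. Eur. Math. Soc.} 17, 2015.
\bibitem{STZ17} C. Sabot, P. Tarr\`es and X. Zeng. The vertex reinforced jump process and a random Schr\"odinger operator on finite graphs. \emph{Ann. Probab.} 45, 2017.
\bibitem{SZ19} C. Sabot and X. Zeng. A random Schr\"odinger operator associated with the vertex reinforced jump process on infinite graphs. \emph{J. Amer. Math. Soc.} 32, 2019.
\bibitem{SZ20} C. Sabot and X. Zeng. Hitting times of interacting drifted Brownian motions and the vertex reinforced jump process. \emph{Ann. Probab.} 48, 2020.
\bibitem{vSW} P. von Soosten and S. Warzel. Non-ergodic delocalization in the Rosenzweig--Porter model. \emph{Lett. Math. Phys.} 109, 2019.
\bibitem{Tropp} J. A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.
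\bibitem{Warren} H. E. Warren. Lower bounds for approximation by nonlinear manifolds. \emph{Trans. Amer. Math. Soc.} 133, 1968.
\bibitem{YY} H.-T. Yau and J. Yin. Delocalization of one-dimensional random band matrices. arXiv:2501.01718.
\end{thebibliography}
\end{document}
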